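\documentclass[final]{amsart}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[hidelinks]{hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\G}{\mathbb G}
\newcommand{\cD}{\mathcal D}
\newcommand{\cA}{\mathcal A}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\alt}{alt}
\DeclareMathOperator{\dil}{dil}
\newcommand{\step}[1]{\par\smallskip\noindent\texttt{#1}\par}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}
\begin{document}
\title{The WALA conjecture holds in metric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
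\begin{abstract}
We show that an Ahlfors regular metric space has big biLipschitz pieces of a Carnot group of the same dimension if and only if, at most locations and scales, its Lipschitz functions are almost affine in a coherent system of nondegenerate charts into that group. This settles the metric form of the WALA conjecture of David and Semmes. In particular, it characterizes uniformly rectifiable metric spaces by a quantitative Rademacher theorem.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection*{Background}
Rademacher's Theorem has a quantitative version: by the work of Dorronsoro \cite{Dor}, the balls on which a Lipschitz function on $\R^n$ is not close to an affine function satisfy a Carleson packing condition. David and Semmes \cite{DS} called this property the \emph{weak approximation of Lipschitz functions by affine functions}, or WALA. They showed that uniformly rectifiable subsets of Euclidean space have it, and asked whether it characterizes them among Ahlfors regular sets. The question, known as the WALA conjecture, was answered in the affirmative only recently, by Merlo \cite{Mer}, using Alberti representations and estimates on the width of sets.

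Both sides of this equivalence make sense without an ambient space. Since Cheeger's work \cite{Che}, functions on a metric measure space are differentiated with respect to charts, i.e.\ Lipschitz maps into $\R^n$. Uniform rectifiability of metric spaces has been developed by Bate, Hyde and Schul \cite{BHS}, who characterized it through Gromov--Hausdorff approximation by normed spaces and through corona decompositions.

At the qualitative level the link between the two is understood. Building on \cite{Bat15}, Bate and Li \cite{BL} proved that an $n$-dimensional chart of a differentiability space is rectifiable if the measure has positive and finite $n$-densities. G.~C.~David \cite{GCD} had shown that, in the Ahlfors regular case, the tangents of such a chart are uniformly rectifiable. Antonelli, Le Donne and Merlo \cite{ALM} studied the analogous question for charts with values in a Carnot group. Most recently, Bate \cite{Bat26} obtained Alberti representations, and then rectifiability, from a qualitative form of the WALA in metric spaces. None of these results bounds the size or the distortion of the rectifiable pieces of the space.

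In \cite{Mer} Merlo proposes an extension of the conjecture to Ahlfors regular metric spaces, and announces further work on it. There the dyadic cubes are organized in a corona decomposition, each tree of the decomposition comes with one Lipschitz map into a Carnot group, and this map replaces the Euclidean coordinates on the cubes of the tree. To our knowledge it has not been determined when this condition forces uniform rectifiability, even if the group is $\R^n$.

\subsection*{Results}
Let $X$ be an Ahlfors $s$-regular metric space and let $\G$ be a Carnot group of homogeneous dimension $s$. We prove that $X$ has big pieces which are biLipschitz equivalent to subsets of $\G$ if and only if it satisfies the WALA with respect to a corona decomposition by nondegenerate $\G$-valued charts. Nondegenerate means that no horizontal linear function of the chart is almost constant on a cube of its tree; this is the scale-invariant form of the requirement that differentials be unique. The precise statement is Theorem~\ref{thm:main}. Neither nondegeneracy nor the condition on the dimension can be dropped (Remark~\ref{rem:sharp}). For $\G=\R^n$ we obtain a characterization of the uniformly rectifiable spaces of \cite{BHS}, and a quantitative counterpart of \cite{BL}.

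The proof uses less than the WALA. Only real-valued functions are tested, and the approximating functions may come from any spaces of bounded dimension, depending on the cube and unrelated to the charts. We may also let each tree carry several maps, of which only one needs to be nondegenerate on a given cube. As a consequence, no corona decomposition has to be assumed if $X$ admits a regular map into a Euclidean space (Corollary~\ref{cor:regular}). For subsets of $\R^N$ this gives back Merlo's theorem. We make no claim on the structure of $X$ when only charts of dimension smaller than $s$ are available.

The argument has two parts. The first is an upcrossing inequality (Theorem~\ref{thm:up}): under the WALA, a Lipschitz function cannot alternate many times between scales at which it varies and scales at which it is near a local maximum. Approximate local maxima allow one to \emph{flatten} the function. A flattened function can be wound around the circle to produce many independent functions, and the flatness makes room to repeat this at smaller scales. No Alberti representations are needed. In the second part we observe that a chart whose components have no approximate local maxima is almost open, and we count preimages to show that it is almost injective.

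Several ingredients have predecessors. The flattening is a version, for finite chains, of the width functions of \cite{ACP} and of the approximation schemes in \cite{Bat15,SchD}. Superposing oscillating functions of small amplitude goes back to \cite[Sec.~4]{Bat15}, and we glue them over disjoint cubes as Schioppa does with his tiles \cite[Sec.~4]{SchL}. Functions which are independent at one and the same scale are used against the WALA in \cite{Bat26}. Obtaining biLipschitz pieces from a packing estimate on the places where a map folds is an idea of David \cite{Dav} and Jones \cite{Jon}.

\subsection*{Organization}
Section~\ref{sec:back} collects material on cubes and Carnot groups and defines the conditions that we compare. Section~\ref{sec:up} proves the upcrossing inequality. In Section~\ref{sec:charts} we deduce that charts are almost open, and then almost injective, on most cubes. In Section~\ref{sec:main} we assemble the biLipschitz pieces, prove the converse implication, and conclude.

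\subsection*{Notational conventions}
Balls are closed. A set is $r$-separated if distinct points of it are at distance at least $r$. We write $a\lesssim b$ if $a\le Cb$, where $C$ depends only on the regularity constants of $X$, on $\G$, on the constants in the hypotheses, and on parameters that have already been fixed. In particular $C$ never depends on a cube or on a function.

\section{Background Material}\label{sec:back}

\subsection{Cubes and trees}
Throughout, $(X,d)$ is a complete metric space with more than one point, and $\mu$ is an \textbf{Ahlfors $s$-regular} Borel measure on it, $s>0$:
\[
C_0^{-1}r^s\le\mu(B(x,r))\le C_0r^s\qquad(x\in X,\ 0<r\le\diam X).
\]
Thus balls are compact and $\mu$ is comparable to $\mathcal H^s$. By \cite{Chr,HK} there are $\rho\in(0,\frac1{100}]$, $c_0\in(0,1)$, scales $\ell_j=\ell_0\rho^j$, and nested partitions $\cD_j$ of $X$ into Borel sets, such that each $Q\in\cD_j$ has a centre $z_Q$ with
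\[
B(z_Q,c_0\ell_j)\subset Q,\qquad \diam Q\le\ell_j .
\]
We only use generations $j$ with $\ell_j\le\diam X$. A cube remembers its generation, and an inclusion between cubes means that the first is a descendant of the second, or equal to it. The difference of the generations is then the \textbf{depth} of the first in the second. For $Q\in\cD_j$ we put $\ell(Q)=\ell_j$ and $B_Q=B(z_Q,2\ell(Q))$. Note that $Q'\subset Q$ implies $B_{Q'}\subset B_Q$. The family of cubes contained in $R$ is denoted by $\cD(R)$.

\begin{defn}[Packing and trees]
A family $\mathcal F\subset\cD(R)$ \textbf{packs} in $R$ with constant $C$ if $\sum_{Q\in\mathcal F}\mu(Q)\le C\mu(R)$. When we do not name the constant we mean $C\lesssim1$. A \textbf{tree} with \textbf{top} $R$ is a family $\cS\subset\cD(R)$ which contains $R$ and the parent of each of its other elements. The \textbf{stopping cubes} of $\cS$ are the cubes not in $\cS$ whose parent is in $\cS$. They are pairwise disjoint.
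\end{defn}

For a bounded set $E\subset X$, let $|E|_j$ be $\ell_j^s$ times the largest cardinality of an $\ell_j$-separated subset of $E$. This quantity is subadditive in $E$, and for each $j'\ge j$
\begin{equation}\label{eq:cover}
\sum\{\mu(Q):Q\in\cD_{j'},\ B_Q\cap E\ne\emptyset\}\lesssim|E|_j ,
\end{equation}
because these cubes lie within distance $4\ell_j$ of a maximal $\ell_j$-separated subset of $E$.

\begin{lem}[Holes pack]\label{lem:holes}
Let $R\in\cD_{j_0}$, let $D\ge0$ be an integer and $\delta\in(0,1)$. For $j\ge j_0$ let $Z_j\supset Z_{j+1}$ be subsets of $X$, and let $I_j\subset B(z_R,3\ell(R))$. Assume that for each $x\in I_j$ one has $d(x,Z_j)\le2\ell_j$, and that there is a $w\in B(x,3\ell_j)$ with $d(w,Z_{j+D})\ge\delta\ell_j$. Then $\sum_{j\ge j_0}|I_j|_j\le C\mu(R)$, where $C$ depends only on $D$, $\delta$ and the regularity constants.
\end{lem}
\begin{proof}
For each $j$ take a largest $\ell_j$-separated subset of $I_j$, and attach to each of its points the ball $B(w,\delta\ell_j/2)$. These balls have measure $\gtrsim\ell_j^s$, lie in $B(z_R,7\ell(R))$, and have bounded overlap for fixed $j$. A point $v$ of such a ball satisfies $d(v,Z_j)\le6\ell_j$ and $d(v,Z_{j+D})\ge\delta\ell_j/2$. If this holds for $j$ and for $j'\ge j+D$, then $\delta\ell_j/2\le6\ell_{j'}$. So it holds for boundedly many $j$, and the whole family of balls has bounded overlap.
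\end{proof}

In particular, for every cube $P$ and $k\ge1$:
\begin{equation}\label{eq:layer}
\mu\bigl(\{x\in P:d(x,X\setminus P)<\rho^k\ell(P)\}\bigr)\lesssim\mu(P)/k .
\end{equation}
Indeed, each such $x$ lies in at least $k$ cubes $Q\subset P$ with $d(z_Q,X\setminus P)\le2\ell(Q)$. These cubes pack in $P$, by \eqref{eq:cover} and Lemma~\ref{lem:holes} applied to their centres with $Z_j=X\setminus P$ and $w=z_Q$.

\subsection{Carnot groups}
We fix a Carnot group $\G$, a Euclidean norm on its horizontal layer $V$, and the corresponding Carnot--Carath\'eodory distance $d$. The dilations are $\dil_\lambda$, and $\pi:\G\to V$ is the horizontal projection, which is a $1$-Lipschitz homomorphism. We write $\dim\G$ for the homogeneous dimension, and normalize the Haar (outer) measure so that $|B(g,r)|=r^{\dim\G}$. The case $\G=V=\R^n$ is included. We need two standard facts.

\begin{lem}[Continuity of endpoints]\label{lem:end}
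For each $\delta>0$ there is a $\delta'>0$ with the following property. If $\gamma,\tilde\gamma:[0,1]\to\G$ are $1$-Lipschitz, $\gamma(0)=\tilde\gamma(0)$ and $\sup|\pi\gamma-\pi\tilde\gamma|\le\delta'$, then $d(\gamma(1),\tilde\gamma(1))\le\delta$.
\end{lem}
\begin{proof}
Otherwise a left translation and the Arzel\`a--Ascoli Theorem give two different Lipschitz curves with the same starting point and the same projection. Lipschitz curves are horizontal, so this contradicts the uniqueness of horizontal lifts.
\end{proof}

For $f:\G\to\R$ let
\[
\alpha_f(h,r)=\frac1r\inf_{c\in\R,\ |\xi|\le1}\ \sup_{B(h,r)}|f-c-\langle\xi,\pi\rangle| .
\]
The next lemma is a weak form of Dorronsoro's Theorem; see \cite{FO,Ryo} for sharper results.

\begin{lem}[The WALA in $\G$]\label{lem:pansu}
For each $\varepsilon>0$ there is a $C$ such that, for every $1$-Lipschitz $f:\G\to\R$ and every ball $B(g,T)$,
\[
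\int_0^T\bigl|\{h\in B(g,T):\alpha_f(h,r)>\varepsilon\}\bigr|\,\frac{dr}r\le C\,|B(g,T)| .
\]
\end{lem}
\begin{proof}
Let $\{\psi_i\}$ be $L^1$-dense among the smooth functions with mean zero and compact support in the open unit ball, and let $\nabla$ be the horizontal gradient. There is an $N$ such that $|\int\psi_i\nabla f|\le1/N$ for all $i\le N$ implies $\alpha_f(e,1)\le\varepsilon$. Otherwise a uniform limit of counterexamples would have constant horizontal gradient on the open unit ball, without being of the form $c+\langle\xi,\pi\rangle$ there. Hence $\alpha_f(h,r)>\varepsilon$ implies $|\int\psi_i(k)\nabla f(h\dil_rk)\,dk|>1/N$ for some $i\le N$. Now apply the Littlewood--Paley inequality \cite[Ch.~7]{FS}
\[
\int_0^\infty\!\!\int_\G\Bigl|\int\psi_i(k)F(h\dil_rk)\,dk\Bigr|^2dh\,\frac{dr}r\le C_i\|F\|_{L^2}^2
\]
to $F=\chi_{B(g,2T)}\nabla f$.
\end{proof}

\subsection{The WALA and atlases}

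\begin{defn}[Generalized WALA]\label{def:wala}
The space $X$ satisfies the \textbf{generalized WALA} if there are $m\ge1$ and $C_W:(0,\infty)\to(0,\infty)$ with the following property. For every cube $R$ one can attach to each $Q\in\cD(R)$ a linear space $\cA_Q\subset L^1(\mu|_{B_Q})$ of dimension at most $m$ so that, for every $\varepsilon>0$ and every $1$-Lipschitz $f:X\to\R$, the cubes $Q\in\cD(R)$ with
\[
\Omega(f,Q):=\inf_{a\in\cA_Q}\frac1{\ell(Q)\mu(B_Q)}\int_{B_Q}|f-a|\,d\mu>\varepsilon
\]
pack in $R$ with constant $C_W(\varepsilon)$.
\end{defn}

For $X\subset\R^N$, taking $\cA_Q$ to be the affine functions gives the usual WALA. The variants with $L^q$ averages or suprema, or with a bound on the slopes, all imply Definition~\ref{def:wala}.

\begin{defn}[Charts and atlases]\label{def:atlas}
Let $A\subset X$ be closed and let $\varphi:A\to\G$ be $1$-Lipschitz. We say that $\varphi$ is \textbf{$\kappa$-nondegenerate} on $Q$ if, for every unit $\xi\in V$, the oscillation of $\langle\xi,\pi\varphi\rangle$ on $A\cap B_Q$ is at least $\kappa\ell(Q)$. In particular $A\cap B_Q\ne\emptyset$.

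We say that $X$ \textbf{has $\G$-atlases} if there are $J\ge1$, $\kappa\in(0,1)$ and $C_A$ such that, for every cube $R$, the family $\cD(R)$ can be partitioned into trees satisfying:
\begin{description}
\item[(At1)] the tops of the trees pack in $R$ with constant $C_A$;
\item[(At2)] each tree with more than one cube carries a \textbf{chart}, i.e.\ a closed set $A$ and $1$-Lipschitz maps $\varphi_1,\dots,\varphi_J:A\to\G$, such that on each cube of the tree at least one $\varphi_i$ is $\kappa$-nondegenerate.
\end{description}
\end{defn}

The trees with a single cube play the role of the bad cubes of a corona decomposition. Maps with uniformly bounded Lipschitz constants become $1$-Lipschitz after a dilation. The setting of \cite{Mer} corresponds to $J=1$ and $A=X$. We allow $A\ne X$ because Lipschitz maps into $\G$ cannot be extended in general.

\section{An upcrossing inequality for Lipschitz functions}\label{sec:up}

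In this section $u:X\to\R$ is $1$-Lipschitz.

\begin{defn}[Active and critical cubes]
A cube $R$ is \textbf{$(\kappa,L)$-active} for $u$ if the oscillation of $u$ on $B_Q$ is at least $\kappa\ell(Q)$ for every $Q\subset R$ of depth at most $L$. For $\theta\in(0,\frac18]$, a cube $P$ is \textbf{$\theta$-critical} for $u$ if there is an $x_P\in P$ such that
\[
u\le u(x_P)+\ell(P)\quad\text{on }B(x_P,\ell(P)/\theta).
\]
\end{defn}

Criticality is a one-sided condition, and $u$ may well have slope $1$ on a critical cube. It nevertheless allows us to remove that slope.

\begin{lem}[Flattening]\label{lem:flat}
Let $\cP$ be a family of pairwise disjoint $\theta$-critical cubes with $\ell(P)\le\ell_*$ for all $P\in\cP$. Then there is a $2$-Lipschitz function $g$ on $X$, with $u-2\ell_*\le g\le u$, whose restriction to each $P\in\cP$ is $8\theta$-Lipschitz.
\end{lem}
\begin{proof}
Put $t_P=\ell(P)/(2\theta)$. For every $x\in P$ we have $B(x,t_P)\subset B(x_P,\ell(P)/\theta)$, and hence
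\begin{equation}\label{eq:crit}
u\le u(x)+2\ell(P)=u(x)+4\theta t_P\quad\text{on }B(x,t_P).
\end{equation}
Consider finite chains $x_0,\dots,x_n$ in $X$. A step $(x_i,x_{i+1})$ is \emph{inner} if both its points lie in the same $P\in\cP$. The cost of a step is $8\theta$ times its length if it is inner, and $1+8\theta$ times its length otherwise. The cost of a chain is the sum of the costs of its steps. We claim that
\begin{equation}\label{eq:chain}
u(x_n)-u(x_0)\le\text{cost}+2\ell_* .
\end{equation}

Scan the chain starting from $i=0$. If the step $(x_i,x_{i+1})$ is not inner, bound the increment of $u$ by the length of the step and pass to $i+1$. If it is inner, in $P$, let $k$ be the largest index such that the subchain from $x_i$ to $x_k$ has length at most $t_P$. Then $k>i$, as $\ell(P)\le t_P$. Call this subchain a \emph{block}, and pass to $k$. By \eqref{eq:crit} the increment of $u$ over the block is at most $4\theta t_P=2\ell(P)$.

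At most one block ends at $x_n$, and it contributes at most $2\ell_*$. For any other block, $t_P$ is less than the length of the block together with the following step. Each step belongs to at most one block and follows at most one block. So these blocks contribute at most $8\theta$ times the length of the chain, and \eqref{eq:chain} follows.

Define $g(y)$ as the infimum of $u(x_0)+\text{cost}$ over all chains ending at $y$. The trivial chain gives $g\le u$, and \eqref{eq:chain} gives $g\ge u-2\ell_*$. Both Lipschitz bounds follow by appending one step to a chain.
\end{proof}

\begin{defn}[Alternations]
Given $\kappa,L,\theta$, an \textbf{alternation} of length $k$ in a cube $R_0$ is a sequence of cubes
\[
R_0\supset R_1\supset P_1\supset R_2\supset P_2\supset\dots\supset R_k\supset P_k
\]
in which, for $i\ge1$, $R_i$ is $(\kappa,L)$-active, $P_i$ is $\theta$-critical, and $P_i$ has depth at least $L$ in $R_i$. For $x\in R_0$, let $\alt(x)$ be the supremum of the lengths of the alternations with $x\in P_k$, and $0$ if there are none.
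\end{defn}

\begin{thm}[Upcrossing inequality]\label{thm:up}
Assume that $X$ satisfies the generalized WALA. For each $\kappa\in(0,1)$ there are $L=L(\kappa)\ge1$, $\theta=\theta(\kappa)\in(0,\frac18]$ and $C$ such that, for every $1$-Lipschitz $u$ and every cube $R_0$,
\[
\int_{R_0}\alt\,d\mu\le C\mu(R_0).
\]
\end{thm}
\begin{proof}
\step{Step 1: Stopping times.}
Let $\cP_0=\{R_0\}$. Let $\cR_i$ consist of the maximal active cubes inside the cubes of $\cP_{i-1}$. For $R\in\cR_i$ let $\cP(R)$ consist of the maximal cubes among the critical cubes of depth at least $L$ in $R$, and put $\cP_i=\bigcup_{R\in\cR_i}\cP(R)$. By induction, the cubes $R_i$ and $P_i$ of any alternation lie in cubes of $\cR_i$ and $\cP_i$ respectively. Thus $\{\alt\ge i\}=\bigcup\cP_i$. The construction starts afresh in each cube of $\cP_K$. So it suffices to find $K$, $L$ and $\theta$ such that, for all $u$ and $R_0$,
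\begin{equation}\label{eq:half}
\mu\Bigl(\bigcup\cP_K\Bigr)\le\tfrac12\mu(R_0);
\end{equation}
then $\mu(\{\alt\ge kK\})\le2^{-k}\mu(R_0)$ for all $k$, and we can take $C=2K$.

\step{Step 2: Choice of the parameters.}
Put $q=m+1$. Fix an integer $h$ with $\rho^h\le\kappa/12$, and let $\tau=\kappa\rho^{qh}/8$. By Lagrange interpolation there is a $c_V\in(0,1)$ such that
\begin{equation}\label{eq:vand}
\max_{0\le\nu\le q}\Bigl|\sum_{k=0}^q\lambda_k\zeta_\nu^k\Bigr|\ge c_V\max_{0\le k\le q}|\lambda_k|
\end{equation}
for all $\lambda_k\in\mathbb C$ and all $\zeta_0,\dots,\zeta_q$ on the unit circle with mutual distances at least $\tau/2$.

Let $K\ge1$ be arbitrary for the moment. Choose an integer $L_0\ge1$ and $\theta>0$ so that, with $\sigma=2\rho^{L_0}/c_0$,
\begin{equation}\label{eq:par1}
K(2\sigma+8q\theta)\le\frac{c_V}{8q}.
\end{equation}
Then choose $L$ so that
\begin{equation}\label{eq:par2}
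L\ge L_0+qh,\qquad2\rho^L\le\tau\rho^{L_0},\qquad K\rho^L\le\frac{c_V}{4q}.
\end{equation}
The constants $c_3$, $\varepsilon$ and $C_1$ below will not depend on $K,L_0,\theta,L$.

\step{Step 3: Constructing and gluing the tiles.}
Let $R\in\cR_i$ with $i\le K$, and put $r_R=\rho^{L_0}\ell(R)$. Lemma~\ref{lem:flat}, applied to $\cP(R)$, gives a function $g_R$ with $u-\tau r_R\le g_R\le u$. Let $\chi_R:X\to[0,1]$ be equal to $1$ on $B(z_R,c_0\ell(R)/2)$, vanish outside $B(z_R,c_0\ell(R))$, and be such that $r_R\chi_R$ is $\sigma$-Lipschitz. For $1\le k\le q$ define complex-valued functions
\[
F_k^{(i)}=\sum_{R\in\cR_i}r_R\,\chi_R\exp(\mathrm i\,k\,g_R/r_R),\qquad F_k=\sum_{i=1}^KF_k^{(i)} .
\]
The term corresponding to $R$ vanishes outside $R$. For $x\ne y$, the quotient $|F_k^{(i)}(x)-F_k^{(i)}(y)|/d(x,y)$ is at most:
\begin{description}
\item[(Sl1)] $\sigma+8q\theta$, if $x$ and $y$ lie in the same cube of $\cP_i$;
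\item[(Sl2)] $\sigma+2q$, if they lie in the same cube of $\cR_i$, but not of $\cP_i$;
\item[(Sl3)] $2\sigma$, if they do not lie in the same cube of $\cR_i$.
\end{description}
The second case occurs for at most one $i$. So by \eqref{eq:par1} each $F_k$ is $3q$-Lipschitz.

\step{Step 4: Independence at the scale of a tile.}
Fix $R\in\cR_i$ with $i\le K$, and write $r=r_R$. Call $Q\subset R$ a \emph{test cube} of $R$ if it has depth $L_0$ and meets $B(z_R,c_0\ell(R)/4)$. Then $\ell(Q)=r$. Since $\sigma\le1/6$, we have $B_Q\subset B(z_R,c_0\ell(R)/2)$, where $\chi_R=1$.

Let $y_0=z_Q$. For $1\le\nu\le q$ apply the activity of $R$ to the cube of depth $\nu h$ in $Q$ which contains $y_0$. This gives a point $y_\nu$ with
\[
\tfrac12\kappa\rho^{\nu h}r\le|u(y_\nu)-u(y_0)|\le d(y_\nu,y_0)\le3\rho^{\nu h}r .
\]
By the choice of $h$, all $y_\nu$ lie in $B(z_Q,r/4)$, and the values $u(y_0),\dots,u(y_q)$ have mutual distances at least $2\tau r$. So the values $g_R(y_\nu)$ have mutual distances in $[\tau r,r]$. The points $\zeta_\nu=\exp(\mathrm i\,g_R(y_\nu)/r)$ are therefore admissible in \eqref{eq:vand}.

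For $i'<i$ the cube $R$ lies in a cube of $\cP_{i'}$. By \textbf{(Sl1)} and \eqref{eq:par1}, the sum $\sum_{i'<i}F_k^{(i')}$ differs on $B_Q$ from its value $\omega_k$ at $z_Q$ by at most $c_Vr/(4q)$. For $i'>i$ we have $|F_k^{(i')}|\le\rho^Lr$ on $R$, so by \eqref{eq:par2} these terms add up to at most $c_Vr/(4q)$. Hence
\[
|F_k(y_\nu)-\omega_k-r\zeta_\nu^k|\le\frac{c_Vr}{2q}.
\]
Let $\lambda_1,\dots,\lambda_q\in\mathbb C$ with $\max_k|\lambda_k|=1$. By \eqref{eq:vand} with $\lambda_0=\sum_k\lambda_k\omega_k/r$, the function $\sum_k\lambda_kF_k$ has modulus at least $c_Vr/2$ at some $y_\nu$. As it is $3q^2$-Lipschitz, its modulus is at least $c_Vr/4$ on $B(y_\nu,c_Vr/(12q^2))\subset B_Q$. Therefore
\begin{equation}\label{eq:indep}
\frac1{\mu(B_Q)}\int_{B_Q}\Bigl|\sum_{k=1}^q\lambda_kF_k\Bigr|\,d\mu\ge c_3r,
\end{equation}
where $c_3>0$ depends only on $q$, $c_V$ and the regularity constants.

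\step{Step 5: Applying the WALA.}
Use the spaces $\cA_Q$ attached to $R_0$, and put $\varepsilon=c_3/(8q^2)$. Consider the $2q$ real and imaginary parts of the functions $F_k/(3q)$, which are $1$-Lipschitz. Suppose that all of them satisfy $\Omega(\cdot,Q)\le\varepsilon$ on a test cube $Q$. Then there are $a_1,\dots,a_q$ in the complexification of $\cA_Q$ such that the mean of $|F_k-a_k|$ over $B_Q$ is at most $7q\varepsilon r$. Since $q>m$, we have $\sum_k\lambda_ka_k=0$ for some $\lambda_k$ with $\max_k|\lambda_k|=1$. This contradicts \eqref{eq:indep}.

So the test cubes of all the $R\in\cR_1\cup\dots\cup\cR_K$ pack in $R_0$ with constant $2qC_W(\varepsilon)$. A test cube determines $R$, and the test cubes of $R$ cover $B(z_R,c_0\ell(R)/4)$. Consequently
\[
K\mu\Bigl(\bigcup\cP_K\Bigr)\le\sum_{i=1}^K\sum_{R\in\cR_i}\mu(R)\le C_1\mu(R_0),
\]
with $C_1$ independent of $K$. Any integer $K\ge2C_1$ gives \eqref{eq:half}.
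\end{proof}

\section{The behaviour of charts on most cubes}\label{sec:charts}

\subsection{Removing the critical cubes}
For a $1$-Lipschitz $\varphi:A\to\G$ and a unit $\xi\in V$, we fix a $1$-Lipschitz extension $u_{\varphi,\xi}:X\to\R$ of $\langle\xi,\pi\varphi\rangle$. For each $\theta$ we fix a finite $\theta/10$-dense subset $\Xi_\theta$ of the unit sphere of $V$.

\begin{defn}[Open trees]
A tree $\cS$ with top $R$ is \textbf{$(\theta,L)$-open} for $\varphi:A\to\G$ if:
\begin{description}
\item[(Op1)] $A\cap B_Q\ne\emptyset$ for every $Q\in\cS$;
\item[(Op2)] no cube of $\cS$ of depth at least $L$ in $R$ is $\theta$-critical for any of the functions $u_{\varphi,\xi}$, $\xi\in\Xi_\theta$.
\end{description}
\end{defn}

\begin{lem}[Decomposition into open trees]\label{lem:open}
Assume that $X$ satisfies the generalized WALA. Let $\cT$ be a tree with top $R_\cT$, carrying a chart as in \textbf{(At2)}. Then $\cT$ can be partitioned into trees whose tops pack in $R_\cT$, and each of which either is a single cube or is $(\theta,L)$-open for one of the $\varphi_i$. Here $(\theta,L)$ ranges in a finite set which does not depend on $\cT$ or on the chart.
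\end{lem}
\begin{proof}
\step{Step 1: Selecting one of the maps.}
With the notation of Theorem~\ref{thm:up}, define $D_0=0$ and, for $1\le\nu\le J$,
\[
\kappa_\nu=\kappa\rho^{D_{\nu-1}},\qquad D_\nu=D_{\nu-1}+L(\kappa_\nu).
\]
A cube $R$ is a \emph{start of type $(i,\nu)$} if $\varphi_i$ is $\kappa_\nu$-nondegenerate on all cubes of depth at most $L(\kappa_\nu)$ in $R$. In that case $R$ is $(\kappa_\nu,L(\kappa_\nu))$-active for every $u_{\varphi_i,\xi}$.

We prove the following claim, a version for trees of Brown's Lemma \cite{Bro}. Let $I$ be a set of $\nu$ indices, and suppose that on each cube of depth at most $D_\nu$ in $Q$ some $\varphi_i$ with $i\in I$ is $\kappa$-nondegenerate. Then some cube of depth at most $D_\nu$ in $Q$ is a start.

For $\nu=1$ the cube $Q$ itself is a start. For $\nu>1$ pick $i\in I$. Suppose that every $Q'$ of depth at most $L(\kappa_\nu)$ in $Q$ contains a cube, of depth at most $D_{\nu-1}$ in $Q'$, on which $\varphi_i$ is $\kappa$-nondegenerate. Then $Q$ is a start of type $(i,\nu)$. If instead some $Q'$ contains no such cube, apply the inductive hypothesis to $Q'$ and $I\setminus\{i\}$. This proves the claim. In particular:
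\begin{equation}\label{eq:brown}
\begin{gathered}
\text{each $Q\in\cT$ contains a cube of depth at most $D_J$}\\
\text{which is a start or does not belong to $\cT$.}
\end{gathered}
\end{equation}

\step{Step 2: The partition.}
Fix a type $(i,\nu)$ for each start $R\in\cT$, and write $\theta=\theta(\kappa_\nu)$, $L=L(\kappa_\nu)$. The \emph{ends} of $R$ are the maximal cubes among those which have depth at least $L$ in $R$ and are $\theta$-critical for some $u_{\varphi_i,\xi}$ with $\xi\in\Xi_\theta$. The cubes of $\cT\cap\cD(R)$ which are not contained in an end of $R$ form a tree $\cS(R)$, and this tree is $(\theta,L)$-open for $\varphi_i$.

Select the maximal starts in $\cT$. Inside each of their ends select the maximal starts belonging to $\cT$, and continue in this way. If $P$ is $R_\cT$ or an end of a selected start, let $\cW(P)$ consist of the cubes of $\cT\cap\cD(P)$ which are not contained in a start belonging to $\cT\cap\cD(P)$. The trees $\cS(R)$ of the selected starts and the families $\cW(P)$ partition $\cT$. We split each $\cW(P)$ into single cubes.

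\step{Step 3: Packing.}
The selected starts containing a point $x$ are nested, and each of them, except possibly the last, has an end containing $x$. Label such a pair of a start and an end by the type $(i,\nu)$ and by a $\xi$ for which the end is critical. There are boundedly many labels, and the pairs with a given label form an alternation for $u_{\varphi_i,\xi}$ in $R_\cT$. By Theorem~\ref{thm:up}, the number of selected starts containing $x$ has bounded mean over $R_\cT$. Thus the selected starts pack in $R_\cT$, and so do their ends.

Let $w_j$ be the total measure of the cubes of generation $j$ in $\cW(P)$. If a cube of $\cD(P)$ is not in $\cW(P)$, then neither are its descendants. So \eqref{eq:brown} gives $w_{j+D_J}\le(1-c)w_j$ with $c\gtrsim1$, and $\cW(P)$ packs in $P$. Summing over $P$ completes the proof.
\end{proof}

\subsection{Charts are almost open}
If every horizontal linear function of $\varphi$ can be increased in small steps, then $\varphi$ can be steered along any geodesic of $\G$.

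\begin{lem}[Steering]\label{lem:steer}
Let $\theta\in(0,\frac18]$, $\delta>0$ and $\beta=\theta/32$. There is a $t_0=t_0(\theta,\delta)\in(0,\frac18]$ with the following property. Let $\varphi:A\to\G$ be $1$-Lipschitz, $x\in A$ and $0<t\le t_0r$. Assume that for each $a\in A\cap B(x,r/4)$ and each unit $\xi\in V$ there is an $a'\in A\cap B(a,t)$ with
\begin{equation}\label{eq:ascent}
\langle\xi,\pi\varphi(a')-\pi\varphi(a)\rangle\ge\theta t/4 .
\end{equation}
Then for each $p\in B(\varphi(x),\beta r)$ there is an $x'\in A\cap B(x,r/4)$ with $d(\varphi(x'),p)\le\delta r$.
\end{lem}
\begin{proof}
Let $N=\lfloor r/(4t)\rfloor\ge r/(8t)$. Let $\gamma:[0,1]\to\G$ be a constant speed geodesic from $\varphi(x)$ to $p$, and put $v_i=\pi\gamma(i/N)$. Then $|v_{i+1}-v_i|\le\beta r/N\le\theta t/4$.

Define points $x_0=x,x_1,\dots,x_N$ as follows. Given $x_i$, put $e_i=v_i-\pi\varphi(x_i)$, and let $x_{i+1}$ be given by \eqref{eq:ascent} for $a=x_i$ and $\xi=e_i/|e_i|$; if $e_i=0$, use any $\xi$. All these points lie in $B(x,r/4)$. We have $\langle e_i,e_{i+1}-e_i\rangle\le0$ and $|e_{i+1}-e_i|\le2t$. Hence $|e_{i+1}|^2\le|e_i|^2+4t^2$, and $|e_i|\le\sqrt{rt}$ for all $i$.

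Let $\tilde\gamma:[0,1]\to\G$ be piecewise geodesic with $\tilde\gamma(i/N)=\varphi(x_i)$. Both $\gamma$ and $\tilde\gamma$ are $r$-Lipschitz, and $\sup|\pi\gamma-\pi\tilde\gamma|\le\sqrt{rt}+2t$. If $t_0$ is small, Lemma~\ref{lem:end}, applied after a dilation by $1/r$, shows that $x'=x_N$ works.
\end{proof}

\subsection{Charts are almost injective}
From now on $c_1=c_0\rho/2$.

\begin{defn}[Resolved cubes]
Let $c_2\in(0,1)$. A $1$-Lipschitz map $\varphi:A\to\G$, with $A$ closed, \textbf{$c_2$-resolves} a cube $Q$ if:
\begin{description}
\item[(Res1)] $d(x,A)\le c_1\ell(Q)$ for every $x\in Q$;
\item[(Res2)] $d(\varphi(x),\varphi(y))\ge c_2\ell(Q)$ whenever $x,y\in A\cap B_Q$ and $d(x,y)\ge c_1\ell(Q)$.
\end{description}
\end{defn}

\begin{rem}\label{rem:single}
Every cube $Q$ is $c_2$-resolved by some map, with $c_2\gtrsim1$. Indeed, a maximal $c_1\ell(Q)$-separated subset of $Q$ has $N\lesssim1$ points, and we can send them to consecutive points of a horizontal line with spacing $c_1\ell(Q)/N$.
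\end{rem}

\begin{thm}\label{thm:resolve}
Let $\cS$ be a tree with top $R$ which is $(\theta,L)$-open for $\varphi:A\to\G$.
\begin{enumerate}
\item If $\dim\G>s$, then $\cS$ packs in $R$.
\item If $\dim\G=s$, then there is a $c_2\gtrsim1$ such that the cubes of $\cS$ which are not $c_2$-resolved by $\varphi$ pack in $R$.
\end{enumerate}
The constants may depend on $\theta$ and $L$.
\end{thm}
\begin{proof}
\step{Step 1: Regular points.}
Put $\beta=\theta/32$. Fix $b=2b_1$, where $b_1$ is an integer with $\rho^{b_1}\le\min(1/16,c_1/2)$; in case (1) it will be taken larger in Step~2. Then fix $D\ge b+L$ with $2\rho^D/\theta\le t_0(\theta,\beta\rho^b)$.

Let $R\in\cD_{j_0}$. For $j\ge j_0$ let $Y_j$ be the union of the cubes of $\cS\cap\cD_j$, so that $Y_j\supset Y_{j+1}$, and let
\[
W_j=\{x\in A:d(x,Y_j)\le2\ell_j\}\subset B(z_R,3\ell(R)).
\]
Call $x\in W_j$ \emph{regular} (at level $j$) if every point of $B(x,\ell_j)$ is at distance less than $\ell_{j+D}/10$ both from $A$ and from $Y_{j+D}$. Let $I_j$ be the set of the remaining points of $W_j$. Lemma~\ref{lem:holes}, applied once with $Z_j=A$ and once with $Z_j=Y_j$, gives
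\begin{equation}\label{eq:irr}
\sum_{j\ge j_0}|I_j|_j\lesssim\mu(R).
\end{equation}
A regular point $x\in W_j$ has the following properties:
\begin{description}
\item[(Reg1)] $A\cap B(x,\ell_j)\subset W_{j+b}$;
\item[(Reg2)] for each $p\in B(\varphi(x),\beta\ell_j)$ there is an $x'\in A\cap B(x,\ell_j/4)$ with $d(\varphi(x'),p)\le\beta\ell_{j+b}$.
\end{description}
The first holds because $Y_{j+D}\subset Y_{j+b}$. For the second, we check the hypothesis of Lemma~\ref{lem:steer} with $r=\ell_j$ and $t=2\ell/\theta$, where $\ell=\ell_{j+D}$.

Let $a\in A\cap B(x,\ell_j/4)$ and let $\xi$ be a unit vector. Choose $\xi'\in\Xi_\theta$ with $|\xi-\xi'|\le\theta/10$, and $w\in Y_{j+D}$ with $d(a,w)<\ell/10$. By \textbf{(Op2)} there is a $w'\in B(w,\ell/\theta)$ with $u_{\varphi,\xi'}(w')>u_{\varphi,\xi'}(w)+\ell$. As $w'\in B(x,\ell_j)$, there is an $a'\in A$ with $d(a',w')<\ell/10$. Then $d(a,a')\le t$ and
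\[
\langle\xi,\pi\varphi(a')-\pi\varphi(a)\rangle\ge\tfrac45\ell-\tfrac1{10}\theta t\ge\tfrac14\theta t,
\]
as required.

\step{Step 2: The case of larger dimension.}
Suppose that $x\in W_j$ is regular. The set $A\cap B(x,\ell_j/4)$ is covered by $C\rho^{-bs}$ balls of radius $\ell_{j+b}$ centred in $A$, with $C$ independent of $b$. By \textbf{(Reg2)}, the ball $B(\varphi(x),\beta\ell_j)$ is covered by the same number of balls of radius $2\ell_{j+b}$. Comparing Haar measures,
\[
(\beta/2)^{\dim\G}\le C\rho^{b(\dim\G-s)}.
\]
In case (1) we choose $b$ so large that this fails. Then $W_j=I_j$ for all $j$. By \textbf{(Op1)}, $B_Q$ meets $W_j$ for each $Q\in\cS\cap\cD_j$. So (1) follows from \eqref{eq:cover} and \eqref{eq:irr}. From now on $\dim\G=s$.

\step{Step 3: Counting preimages.}
For bounded $E\subset A$ and $p\in\G$, let $N_j(E,p)$ be the largest cardinality of an $\ell_j$-separated subset of $\{x\in E:d(\varphi(x),p)\le\beta\ell_j\}$. If $H$ is a maximal $\ell_j$-separated subset of $E$, then
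\[
N_j(E,p)\lesssim\#\{z\in H:d(\varphi(z),p)\le2\ell_j\}.
\]
Since $\dim\G=s$, it follows that
\begin{equation}\label{eq:major}
N_j(E,\cdot)\text{ is bounded by a Borel function with integral }\lesssim|E|_j .
\end{equation}

Let $E_j$ be the set of regular points $z\in W_j$ which have a \emph{partner}, i.e.\ a point $y\in A$ with
\[
2\ell_{j+b}\le d(z,y)\le\ell_j/4,\qquad d(\varphi(z),\varphi(y))\le\beta\ell_{j+b}/2 .
\]
Let $H_j$ be a largest $\ell_j$-separated subset of $E_j$, and put
\[
h_j(p)=\#\{z\in H_j:d(\varphi(z),p)\le\beta\ell_{j+b}/2\}.
\]
Then $\int_\G h_j=(\beta\rho^b/2)^s|E_j|_j$. We claim that, for every $p\in\G$,
\begin{equation}\label{eq:count}
N_{j+b}(W_{j+b},p)\ge N_j(W_j,p)-N_j(I_j,p)+h_j(p).
\end{equation}

Take a set realizing $N_j(W_j,p)$ and discard its points in $I_j$; there are at most $N_j(I_j,p)$ of them. Replace each remaining point $x$ by the point $x'$ given by \textbf{(Reg2)}. By \textbf{(Reg1)} we obtain an $\ell_j/2$-separated subset $H'$ of
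\[
W'=\{x\in W_{j+b}:d(\varphi(x),p)\le\beta\ell_{j+b}\},
\]
with at least $N_j(W_j,p)-N_j(I_j,p)$ elements.

Now let $z$ be counted in $h_j(p)$, with partner $y$. Both points belong to $W'$. Suppose that each of them is at distance less than $\ell_{j+b}$ from a point of $H'$. These two points of $H'$ are at distance less than $\ell_j/4+2\ell_{j+b}\le\ell_j/2$, so they coincide. This contradicts $d(z,y)\ge2\ell_{j+b}$. Hence one of $z,y$ is at distance at least $\ell_{j+b}$ from $H'$, and we add it to $H'$. The points added for different $z$ are at distance at least $\ell_j/2$ from each other. The resulting subset of $W'$ is $\ell_{j+b}$-separated, which proves \eqref{eq:count}.

Sum \eqref{eq:count} over finitely many consecutive $j$ in a residue class modulo $b$, and integrate in $p$. Using \eqref{eq:major}, \eqref{eq:irr} and $|W_j|_j\lesssim\mu(R)$, we obtain
\begin{equation}\label{eq:coll}
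\sum_{j\ge j_0}|E_j|_j\lesssim\mu(R).
\end{equation}

\step{Step 4: Conclusion.}
Put $c_2=\beta\rho^{b_1}/2$. Let $Q\in\cS\cap\cD_{j+b_1}$ with $j\ge j_0$, and assume that $B_Q$ does not meet $I_j\cup E_j$. The set $A\cap B_Q$ is nonempty and contained in $W_j$, so it consists of regular points. For such a point $x$ we have $Q\subset B(x,\ell_j)$, and \textbf{(Res1)} follows from $\ell_{j+D}\le c_1\ell(Q)$. If $x,y\in A\cap B_Q$ and $d(x,y)\ge c_1\ell(Q)$, then
\[
2\ell_{j+b}\le d(x,y)\le4\ell(Q)\le\ell_j/4 .
\]
As $y$ is not a partner of $x$, we get $d(\varphi(x),\varphi(y))>\beta\ell_{j+b}/2=c_2\ell(Q)$. Thus $Q$ is $c_2$-resolved. The cubes excluded by our assumption pack in $R$ by \eqref{eq:cover}, \eqref{eq:irr} and \eqref{eq:coll}, and so do the first $b_1$ generations of $\cS$.
\end{proof}

\section{Uniform rectifiability}\label{sec:main}

\subsection{Assembling the biLipschitz pieces}

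\begin{lem}\label{lem:embed}
Suppose that $\cD(R_0)$ is partitioned into trees whose tops pack in $R_0$ with constant $C_2$, and that for each tree there is one map which $c_2$-resolves all its cubes. Then for each $\varepsilon>0$ there is a Borel set $G\subset R_0$, with $\mu(R_0\setminus G)\le\varepsilon\mu(R_0)$, which admits an $M$-biLipschitz embedding into $\G$. Here $M$ depends only on $\varepsilon,c_2,C_2$ and the regularity constants.
\end{lem}
\begin{proof}
\step{Step 1: One tree.}
Let $\cS$ be one of the trees, with top $R$ and map $\varphi:A\to\G$. Its stopping cubes are tops of other trees. For each stopping cube $P$, \textbf{(Res1)} for the parent of $P$ gives a point $a_P\in A\cap B(z_P,c_0\ell(P)/2)$. Thus $a_P\in P$ and $d(a_P,X\setminus P)\ge c_0\ell(P)/2$. For $x\in P$ put $a(x)=a_P$ and $\ell(x)=\ell(P)$. If $x\in R$ lies in no stopping cube, then $x\in A$, by \textbf{(Res1)} and because $A$ is closed; we put $a(x)=x$ and $\ell(x)=0$.

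Let $x,y\in R$ be distinct and not in the same stopping cube, and let $\Delta=d(a(x),a(y))\in(0,\ell(R)]$. Then
\begin{equation}\label{eq:delta}
\Delta\ge\tfrac12c_0\max(\ell(x),\ell(y)),\qquad|\Delta-d(x,y)|\le\ell(x)+\ell(y).
\end{equation}
Let $Q$ be the deepest cube of $\cS$ which contains $a(x)$ and has $\ell(Q)\ge\Delta$. Both $a(x)$ and $a(y)$ lie in $B_Q$. Consider the child of $Q$ containing $a(x)$. If it belongs to $\cS$, then $\Delta>\rho\ell(Q)$. If not, it is the stopping cube containing $x$, and $\Delta\ge c_0\rho\ell(Q)/2$ by \eqref{eq:delta}. In both cases \textbf{(Res2)} applies, and
\begin{equation}\label{eq:bilip}
c_2\Delta\le d\bigl(\varphi(a(x)),\varphi(a(y))\bigr)\le\Delta .
\end{equation}

\step{Step 2: The set G.}
Let $G$ be the set of points $x\in R_0$ which lie in at most $k$ tops, and satisfy $d(x,X\setminus P)\ge\rho^k\ell(P)$ for each top $P\ne R_0$ containing them. By the packing condition and \eqref{eq:layer}, $\mu(R_0\setminus G)\lesssim C_2\mu(R_0)/k$. Fix $k$ so that this measure is at most $\varepsilon\mu(R_0)$. If $x,y$ in Step~1 belong to $G$, then $d(x,y)\ge\rho^k\max(\ell(x),\ell(y))$. Together with \eqref{eq:delta} this gives
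\begin{equation}\label{eq:comp}
(1+4/c_0)^{-1}d(x,y)\le\Delta\le(1+2\rho^{-k})\,d(x,y).
\end{equation}

\step{Step 3: Induction on the level.}
The level of a top is the number of tops containing it, itself included. We construct biLipschitz maps $\psi_R:G\cap R\to\G$ by downward induction on the level of $R$. For levels larger than $k$ the set $G\cap R$ is empty.

Suppose that $M'$-biLipschitz maps $\psi_P$ have been constructed for the stopping cubes $P$ of the tree with top $R$. After a left translation, $\psi_P$ takes values in $B(e,M'\ell(P))$. Put $\lambda=c_0c_2/(8M')$ and define
\[
\psi_R(x)=\begin{cases}\varphi(a_P)\cdot\dil_\lambda\psi_P(x)&\text{if $x$ lies in the stopping cube $P$,}\\ \varphi(x)&\text{if $x$ lies in no stopping cube.}\end{cases}
\]
On each $G\cap P$ this map is $M'/\lambda$-biLipschitz. For any other pair $x\ne y$, by \eqref{eq:delta} the points $\psi_R(x)$ and $\psi_R(y)$ are within $c_2\Delta/4$ of $\varphi(a(x))$ and $\varphi(a(y))$ respectively. By \eqref{eq:bilip},
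\[
c_2\Delta/2\le d(\psi_R(x),\psi_R(y))\le2\Delta .
\]
In view of \eqref{eq:comp}, $\psi_R$ is biLipschitz with a constant depending only on $M'$, $k$, $c_2$, $c_0$ and $\rho$. After $k$ steps we obtain $\psi_{R_0}$.
\end{proof}

\subsection{Atlases from big pieces}
In this subsection $\dim\G=s$. We say that $X$ has \textbf{big projections} to $\G$ if there is an $\eta>0$ such that, for every cube $R$, there are a closed set $A$ and a $1$-Lipschitz map $\varphi:A\to\G$ with $|\varphi(A\cap R)|\ge\eta\mu(R)$.

\begin{lem}\label{lem:proj}
If $X$ has big projections to $\G$, then it has $\G$-atlases with $J=1$. The chart of each tree is the map $\varphi:A\to\G$ attached to its top, and $A$ meets every cube of the tree.
\end{lem}
\begin{proof}
Given $R$, let $\cT(R)$ consist of the cubes $Q\subset R$ such that $|\varphi(A\cap Q')|\ge\eta\mu(Q')/2$ whenever $Q\subset Q'\subset R$. The images of the stopping cubes have total measure at most $\eta\mu(R)/2$. Let $Y_j$ be the union of the cubes of generation $j$ in $\cT(R)$. The image of such a cube has measure at most $\ell_j^s$, so
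\[
\eta\mu(R)/2\le|\varphi(A\cap Y_j)|\lesssim\mu(Y_j).
\]
Letting $j\to\infty$, we see that the stopping cubes have total measure at most $(1-c)\mu(R)$, with $c\gtrsim1$. Repeating the construction in each stopping cube, we partition $\cD(R)$ into trees whose tops pack with constant $1/c$.

For $Q\in\cT(R)$ the set $\varphi(A\cap Q)$ lies in a ball of radius $\ell(Q)$. If some $\langle\xi,\pi\varphi\rangle$ oscillates by less than $\kappa\ell(Q)$ on $A\cap Q$, then Fubini's Theorem in exponential coordinates gives $|\varphi(A\cap Q)|\lesssim\kappa\ell(Q)^s$. For small $\kappa$ this is impossible.
\end{proof}

\begin{lem}\label{lem:conv}
Suppose that the maps $\varphi$ in Lemma~\ref{lem:proj} are injective, with $M$-Lipschitz inverses. For each of them let $\bar\varphi:X\to V$ be a coordinatewise $1$-Lipschitz extension of $\pi\varphi$. Then Definition~\ref{def:wala} holds with
\begin{equation}\label{eq:aff}
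\cA_Q=\{c+\langle\xi,\bar\varphi\rangle:c\in\R,\ \xi\in V\},
\end{equation}
where $\varphi$ is the chart of the tree containing $Q$.
\end{lem}
\begin{proof}
Since the tops pack, it suffices to consider one tree $\cT$, with top $R$. Let $f$ be $1$-Lipschitz, let $\tilde f:\G\to\R$ be a $1$-Lipschitz extension of $M^{-1}f\circ\varphi^{-1}$, and let $\varepsilon\in(0,1)$. Choose $x_Q\in A\cap Q$ for each $Q\in\cT$.

The cubes for which some $w\in B_Q$ has $d(w,A)\ge\varepsilon\ell(Q)$ pack in $R$, by \eqref{eq:cover} and Lemma~\ref{lem:holes} applied to the points $x_Q$ with $Z_j=A$.

Next consider the cubes with $\alpha_{\tilde f}(\varphi(x_Q),4\ell(Q))>\varepsilon$. For such a cube $\alpha_{\tilde f}>\varepsilon/3$ on $B(\varphi(x_Q),\ell(Q))\times[5\ell(Q),10\ell(Q)]$. These product sets have bounded overlap, as $\varphi^{-1}$ is $M$-Lipschitz. So these cubes pack in $R$ by Lemma~\ref{lem:pansu}.

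For each remaining cube there are $c$ and $\xi$, with $|\xi|\le M$, such that $|f-c-\langle\xi,\bar\varphi\rangle|\lesssim\varepsilon\ell(Q)$ on $A\cap B(x_Q,4\ell(Q))$. Every point of $B_Q$ is within $\varepsilon\ell(Q)$ of that set. Hence the estimate holds on $B_Q$, and $\Omega(f,Q)\lesssim\varepsilon$, with a constant independent of $\varepsilon$.
\end{proof}

\subsection{The WALA characterizes uniform rectifiability}

\begin{thm}\label{thm:main}
Let $X$ be a complete Ahlfors $s$-regular metric space and let $\G$ be a Carnot group with $\dim\G=s$. The following conditions are equivalent, and the constants in each of them control those in the others.
\begin{description}
\item[(BP)] There are $\eta>0$ and $M$ such that each cube $R$ contains a Borel set of measure at least $\eta\mu(R)$ which admits an $M$-biLipschitz embedding into $\G$.
\item[(VBP)] The same holds for every $\eta<1$, with $M$ depending on $\eta$.
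\item[(WALA)] $X$ has $\G$-atlases with $J=1$, and Definition~\ref{def:wala} holds with the spaces \eqref{eq:aff} of affine functions of the charts (and with the constants on cubes that carry no chart).
\item[(Atlas)] $X$ satisfies the generalized WALA and has $\G$-atlases.
\item[(Proj)] $X$ satisfies the generalized WALA and has big projections to $\G$.
\end{description}
Moreover, \textbf{(Atlas)} cannot hold for a Carnot group of dimension larger than $s$.
\end{thm}
\begin{proof}
Clearly \textbf{(VBP)} implies \textbf{(BP)}, and \textbf{(WALA)} implies \textbf{(Atlas)}. By Lemma~\ref{lem:proj}, \textbf{(Proj)} implies \textbf{(Atlas)}.

Assume \textbf{(BP)}. Extend the embeddings to the closures of their domains, and compose them with a dilation to make them $1$-Lipschitz. Both $\mu$ and the Haar measure are comparable to $\mathcal H^s$, so these maps are big projections. Lemmas~\ref{lem:proj} and \ref{lem:conv} then give \textbf{(WALA)} and \textbf{(Proj)}.

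Now assume \textbf{(Atlas)} for a group with $\dim\G\ge s$, and fix a cube $R_0$. Apply Lemma~\ref{lem:open} to the trees of an atlas on $R_0$. We obtain a partition of $\cD(R_0)$ into single cubes and open trees, whose tops pack in $R_0$.

If $\dim\G>s$, then by Theorem~\ref{thm:resolve}(1) the whole family $\cD(R_0)$ packs in $R_0$. This is absurd, because each generation has total measure $\mu(R_0)$.

If $\dim\G=s$, remove from each open tree the cubes which are not resolved by its map, and regard them as single cubes. What remains of the tree splits into trees whose tops are the old top or children of removed cubes. By Theorem~\ref{thm:resolve}(2) the tops of the new partition still pack in $R_0$. By Remark~\ref{rem:single}, every tree of this partition now has one map which $c_2$-resolves all its cubes, for a uniform $c_2>0$. Lemma~\ref{lem:embed} gives \textbf{(VBP)}.
\end{proof}

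Following \cite{BHS}, an Ahlfors $n$-regular metric space is \textbf{uniformly $n$-rectifiable} if it has big pieces of Lipschitz images of subsets of $\R^n$. By Schul's biLipschitz decomposition theorem \cite{Sch} this is equivalent to \textbf{(BP)} for $\G=\R^n$. So Theorem~\ref{thm:main} characterizes uniformly rectifiable metric spaces by the WALA.

Recall from \cite{DS} that a Lipschitz map is \textbf{regular} if there is a $C$ such that the preimage of each ball of radius $r$ can be covered by $C$ balls of radius $Cr$. BiLipschitz embeddings are regular.

\begin{cor}\label{cor:regular}
Let $X$ be a complete Ahlfors $s$-regular metric space which admits a regular map $\Phi:X\to\R^N$. Then $X$ satisfies the generalized WALA if and only if $s$ is an integer and $X$ is uniformly $s$-rectifiable.
\end{cor}
\begin{proof}
One implication is contained in Theorem~\ref{thm:main}. For the other, let $n=\lceil s\rceil$ and assume that $\Phi$ is $1$-Lipschitz. Suppose that $\Phi(Q)$ lies within $\kappa\ell(Q)$ of an affine subspace of dimension less than $n$. Then $\Phi(Q)$ is covered by $\lesssim\kappa^{1-n}$ balls of radius $\kappa\ell(Q)$, and so $\mu(Q)\lesssim\kappa^{s-n+1}\ell(Q)^s$. As $s>n-1$, this is impossible for a small fixed $\kappa$.

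Hence we can choose $y_0,\dots,y_n\in Q$ so that each $\Phi(y_k)$, $k\ge1$, is at distance at least $\kappa\ell(Q)$ from the affine span of its predecessors. In particular $n\le N$. The vectors $\Phi(y_k)-\Phi(y_0)$ have length at most $\ell(Q)$, and span a parallelepiped of volume at least $(\kappa\ell(Q))^n$. By the Cauchy--Binet formula, their images under one of the coordinate projections $\Pi:\R^N\to\R^n$ have determinant $\gtrsim\ell(Q)^n$ in absolute value. So $\Pi\circ\Phi$ is $\kappa'$-nondegenerate on $Q$, with $\kappa'\gtrsim1$.

Thus $X$ has $\R^n$-atlases consisting of a single tree, with $A=X$ and $J=\binom Nn$. Theorem~\ref{thm:main} shows that $s=n$ and that \textbf{(BP)} holds.
\end{proof}

\begin{rem}[The hypotheses are needed]\label{rem:sharp}
A coordinate function on the four-corner Cantor set is nondegenerate on every cube, and this $1$-regular set is purely unrectifiable. So atlases alone do not imply \textbf{(BP)}.

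The first Heisenberg group is $4$-regular, and no subset of it of positive measure embeds biLipschitzly in a Euclidean space \cite{Pan,Sem}. By Lemma~\ref{lem:pansu} it satisfies the WALA with respect to the map $\pi$ into $\R^2$, and hence also with respect to the map $(\pi,0,0)$ into $\R^4$. The first map is nondegenerate, but its target has too small a dimension. The second has a target of the right dimension, but it is degenerate.
\end{rem}

\end{document}
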